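\documentclass{amsart}

\usepackage{amssymb}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\curl}{curl}

\allowdisplaybreaks

\begin{document}

\title[Natural regularity up to free surfaces and interfaces]{Natural Sobolev regularity up to free surfaces and interfaces for power-law systems}
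\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Power-law solids and fluids are governed by systems of $p$-Laplace type for the symmetric gradient $\cE u$. We prove that $|\cE u|^{(p-2)/2}\cE u$ has square integrable first derivatives up to smooth surfaces carrying traction, frictional slip or unilateral contact conditions, and up to smooth interfaces between materials with different exponents. A parallel result is obtained for coercive operators of any order, and covers free, hinged and clamped plates. All exponents $1<p<\infty$ and all dimensions are allowed. These results follow from one inequality, which involves no boundary condition: for a power law coupling two fields subject to complementary differential constraints, the tangential derivatives control the full gradient in every bounded $C^1$ domain.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

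The equilibrium of a power-law solid and the slow steady motion of a power-law fluid in a domain $\Omega\subset\R^n$, $n\ge2$, are described by the systems
\begin{equation}\label{solid}
-\divergence \cA(\cE u)=f
\end{equation}
and
\begin{equation}\label{fluid}
-\divergence \cA(\cE u)+\nabla\pi=f,\qquad \divergence u=0,
\end{equation}
respectively. The unknown $u\colon\Omega\to\R^n$ is a displacement or a velocity, $\cE u=\frac12(\nabla u+(\nabla u)^T)$, and $\pi$ is the pressure. The constitutive law $\cA\colon\HH\to\HH$ acts on a finite-dimensional Euclidean space $\HH$, which consists of the symmetric matrices in \eqref{solid} and of the trace-free symmetric matrices in \eqref{fluid}. We assume that $\cA(0)=0$ and that, for some $p\in(1,\infty)$, $\nu\ge0$ and $L\ge1$,
\begin{equation}\label{structure}
\begin{aligned}
(\cA(\xi)-\cA(\eta))\cdot(\xi-\eta)&\ge L^{-1}(\nu+|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\
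|\cA(\xi)-\cA(\eta)|&\le L(\nu+|\xi|+|\eta|)^{p-2}|\xi-\eta|
\end{aligned}
\end{equation}
whenever $\xi\ne\eta$. The model case is $\cA(\xi)=|\xi|^{p-2}\xi$, but $\cA$ need not be isotropic or have a potential. Set
\[
\cV(\xi)=(\nu+|\xi|)^{\frac{p-2}2}\xi\qquad\text{for $\xi\in\HH$.}
\]
The property $\cV(\cE u)\in W^{1,2}$ is called the \emph{natural regularity} of $u$. It reduces to $u\in W^{2,2}$ when $p=2$, and it is the hypothesis under which optimal finite element error bounds are proved \cite{BBDR}. It is well known to hold in the interior, see e.g.\ \cite{DKa}. The present paper is concerned with its validity up to boundaries and interfaces.

For systems depending on the full gradient, one first bounds the tangential derivatives by difference quotients and then reads off the normal derivative from the system. The second step is a pointwise computation and does not depend on the boundary condition. It breaks down for \eqref{solid} and \eqref{fluid}, and the available substitutes are tied to particular boundary conditions.

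For \eqref{solid} with Dirichlet data, natural regularity was proved in \cite{SS} near a flat boundary, in \cite{BR20} in smooth domains for $p\le2$, and in \cite{BD} for every $p>1$. For \eqref{fluid} it is known under the perfect slip condition \cite{Eb,KT}. The results of \cite{BdV,BKR,BR17} on flows near a wall lose some regularity in the normal direction, and more is known in the plane \cite{KMS}. For power-law materials under mixed boundary conditions, and for quasilinear transmission problems, estimates of fractional order are given in \cite{Kn06,Kn04}. We know of no result giving natural regularity, for general $p$ and $n$, at a traction-free surface, at a wall with friction, or at an interface between two materials.

The obstruction is visible on explicit solutions.

\begin{example}\label{ex}
Let $\cA(\xi)=|\xi|^{p-2}\xi$ and $\Omega=\{x_n>0\}$. The bending field
\[
u(x)=(2x_1x_n,0,\dots,0,-x_1^2),\qquad \cE u=2x_n\,e_1\otimes e_1,
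\]
solves \eqref{solid} with $f=0$ and has zero traction on $\partial\Omega$. The Poiseuille flow $u(x)=x_n^{p'}e_1$, where $p'=p/(p-1)$, solves \eqref{fluid} with $f=0$ and a pressure proportional to $x_1$. In both cases all tangential derivatives of $\cV(\cE u)$ vanish, while the normal derivative does not. Hence the latter admits no pointwise bound in terms of the former and of $f$.
\end{example}

The first field is taken from \cite[Example 1.1]{BCDP}, where it shows that the stress $\cA(\cE u)$ need not belong to $W^{1,2}$ if $p\le\frac32$. That paper proves interior $W^{1,2}$ regularity of the stress in a range of exponents; see also \cite{CZ} for related work.

Our first theorem gives natural regularity under all the conditions mentioned above. To state it, let $\Omega$ be a bounded smooth domain, and let $\Gamma\subset\Omega$ be a smooth compact hypersurface without boundary, possibly empty or disconnected. Each component $\Omega_i$ of $\Omega\setminus\Gamma$ is filled with a solid or with a fluid, whose law $\cA_i$ satisfies \eqref{structure} with its own parameters $p_i$ and $\nu_i$. The corresponding function $\cV$ is denoted by $\cV_i$.

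Put $\Sigma=\partial\Omega\cup\Gamma$, and let $\nn$ be a smooth unit normal field on $\Sigma$ that points outwards on $\partial\Omega$. If $v$ has restrictions $v_i\in W^{1,p_i}(\Omega_i;\R^n)$, we write $[v]=v^--v^+$ for its jump across $\Sigma$. Here $v^+$ is the trace from the side into which $\nn$ points, and $v^+=0$ on $\partial\Omega$. On each component of $\Sigma$ we fix constants $\beta\ge0$ and $q\ge1$, and we impose at most one of the constraints
\begin{equation}\label{constraints}
[v]\cdot\nn\le0,\qquad [v]\cdot\nn=0,\qquad [v]=0.
\end{equation}
Let
\[
j(v)=\int_\Sigma\beta\,|[v]|^q\,d\cH^{n-1},
\]
and let $\cK$ be the set of all such $v$ that fulfil the chosen constraints, are divergence-free in the fluid phases, and have $j(v)<\infty$. Given a body force $f$ and surface forces $g_i$ on $\partial\Omega_i$, a \emph{weak solution} is a function $u\in\cK$ such that
\begin{multline}\label{VI}
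\sum_i\int_{\Omega_i}\cA_i(\cE u)\cdot\cE(v-u)\,dx+j(v)-j(u)\\
\ge\int_\Omega f\cdot(v-u)\,dx+\sum_i\int_{\partial\Omega_i}g_i\cdot(v_i-u_i)\,d\cH^{n-1}
\qquad\text{for all $v\in\cK$.}
\end{multline}
Table \ref{table} lists the main cases. A Dirichlet condition may also be prescribed on any component of $\partial\Omega$.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Constraint & Friction & Condition\\
\hline\hline
none & $\beta=0$ & prescribed traction, free surface\\
\hline
$[v]\cdot\nn\le0$ & $\beta=0$ & Signorini contact\\
\hline
$[v]\cdot\nn=0$ & $\beta>0$, $q=2$ & Navier slip\\
\hline
$[v]\cdot\nn=0$ & $\beta>0$, $q=1$ & Tresca friction\\
\hline
$[v]\cdot\nn=0$ & $\beta>0$, $q>1$ & power-law sliding\\
\hline
$[v]=0$ on $\Gamma$ & $\beta=0$ & bonded composite, two-phase flow\\
\hline
\end{tabular}
\medskip
\caption{Boundary and interface conditions contained in \eqref{VI}.}
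\label{table}
\end{table}

The assumption on the data is expressed through the integer
\[
k(p)=0\quad\text{if $p\le2$},\qquad k(p)=1\quad\text{if $p>2$}.
\]

\begin{theorem}\label{thm:main}
Assume that $f\in W^{k(p_i),p_i'}(\Omega_i)$ and $g_i\in C^2(\partial\Omega_i)$ for every $i$, and let $u$ be a weak solution of \eqref{VI}. Then
\[
\cV_i(\cE u)\in W^{1,2}(\Omega_i)\qquad\text{for every $i$,}
\]
and
\begin{equation}\label{main-est}
\sum_i\int_{\Omega_i}|\nabla\cV_i(\cE u)|^2dx
\le c\,j(u)+c\sum_i\Big(\nu_i^{p_i}+\|u\|_{W^{1,p_i}(\Omega_i)}^{p_i}+\|f\|_{W^{k(p_i),p_i'}(\Omega_i)}^{p_i'}+\|g_i\|_{C^2(\partial\Omega_i)}^{p_i'}\Big).
\end{equation}
The constant $c$ depends only on $\Omega$, $\Gamma$, $L$ and the exponents $p_i$ and $q$.
\end{theorem}

No relation among the exponents $p_i$ is required, and the degenerate case $\nu_i=0$ is included.

The same obstruction occurs for systems of higher order, such as the equation $\divergence\divergence\cA(\nabla^2u)=f$ of a power-law plate. Consider an operator $\DD=\sum_{|\alpha|=m}\DD_\alpha\partial^\alpha$ of order $m\ge1$, whose coefficients are linear maps from $\R^N$ to a Euclidean space $\HH$. It is called \emph{coercive} if its symbol $\DD(\zeta)=\sum\DD_\alpha\zeta^\alpha$ is injective on $\mathbb C^N$ for every $\zeta\in\mathbb C^n\setminus\{0\}$. Examples are $\nabla^m$, the symmetric gradient and, if $n\ge3$, its trace-free part. For $0\le l\le m$, let $W^{m,p}_l(\Omega)$ be the space of functions in $W^{m,p}(\Omega;\R^N)$ whose derivatives of order less than $l$ vanish on $\partial\Omega$. For plates, the values $l=0,1,2$ correspond to a free, a hinged and a clamped edge.

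\begin{theorem}\label{thm:higher}
Let $\Omega$ be a bounded smooth domain, let $\DD$ be coercive, and let $\cA$ satisfy \eqref{structure}. Assume that $f\in W^{k(p),p'}(\Omega)$ and that $u\in W^{m,p}_l(\Omega)$ satisfies
\begin{equation}\label{higher}
\int_\Omega\cA(\DD u)\cdot\DD v\,dx=\int_\Omega f\cdot v\,dx\qquad\text{for all $v\in W^{m,p}_l(\Omega)$.}
\end{equation}
Then $\cV(\DD u)\in W^{1,2}(\Omega)$, and
\[
\int_\Omega|\nabla\cV(\DD u)|^2dx\le c\Big(\nu^p+\|u\|^p_{W^{m,p}(\Omega)}+\|f\|^{p'}_{W^{k(p),p'}(\Omega)}\Big),
\]
with $c=c(\Omega,\DD,p,L)$.
\end{theorem}

Both theorems are deduced from an inequality that makes no reference to boundary conditions. Let $\cP$ and $\cQ$ be homogeneous differential operators of positive order, with constant real coefficients, acting on $\HH$-valued functions. We call them \emph{complementary} if
\begin{equation}\label{compl}
\ker\cQ(\zeta)=(\ker\cP(\zeta))^\perp\qquad\text{for every $\zeta\in\R^n\setminus\{0\}$.}
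\end{equation}
All the systems above can be written as
\begin{equation}\label{system}
\cP E=0,\qquad \cQ(\cA(E)-F)=0
\end{equation}
in the sense of distributions, for a complementary pair. The first equation is the compatibility condition for the strain $E$, the second is the balance of forces, and $F$ is a potential of the load.

Given a bounded $C^1$ domain $\Omega$, fix a field $\nn\in C(\overline\Omega;\R^n)$ that is a unit normal on $\partial\Omega$, and define the tangential gradient by
\[
\nabla_\tau w=\nabla w\,(\mathrm I-\nn\otimes\nn).
\]

\begin{theorem}\label{thm:principle}
Let $\Omega$ be a bounded $C^1$ domain, let $\cP$ and $\cQ$ be complementary, and let $\cA$ satisfy \eqref{structure}. Assume that $E\in L^p(\Omega;\HH)$ and $F\in W^{k(p)+1,p'}(\Omega;\HH)$ satisfy \eqref{system} in $\Omega$. Then $\cV(E)\in W^{1,2}_{\rm loc}(\Omega)$, and
\begin{equation}\label{principle}
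\int_\Omega|\nabla\cV(E)|^2dx\le c\bigg(\int_\Omega|\nabla_\tau\cV(E)|^2dx+\int_\Omega(\nu+|E|)^p\,dx+\|F\|^{p'}_{W^{k(p)+1,p'}(\Omega)}\bigg),
\end{equation}
with $c=c(\Omega,\nn,\cP,\cQ,p,L)$.
\end{theorem}

The proof of Theorem \ref{thm:principle} rests on the observation that the solutions of Example \ref{ex}, although they rule out a pointwise bound, carry little energy near the boundary. If a solution of \eqref{system} with $F=0$ depends on $x_n$ only, then the components $\cP(e_n)E$ of the strain and $\cQ(e_n)\cA(E)$ of the stress are polynomials. By a pointwise inequality, these components together control $\cV(E)$. As a consequence, the squared oscillation of $\cV(E)$ across a layer of relative width $\vartheta$ is at most of order $\vartheta^\kappa$, where
\[
\kappa=\min\{p,p'\}>1.
\]
We prove that arbitrary solutions obey the same bound in the mean, up to an error given by their tangential derivatives. An interior estimate then bounds the Dirichlet integral of $\cV(E)$ over the layer, with a gain of $\vartheta^{\kappa-1}$. This gain allows us to sum over all layers. The use of interior estimates and of Hardy's inequality to reach the boundary is reminiscent of the proof of Korn's inequality in \cite{KO}.

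Section \ref{S:young} recalls the Young functions attached to \eqref{structure}. Section \ref{S:constraints} contains two inequalities for complementary operators, and Section \ref{S:interior} the interior estimate. The decay in a layer is established in Section \ref{S:layer}, and Theorem \ref{thm:principle} in Section \ref{S:principle}. In Section \ref{S:main} we estimate the tangential derivatives and prove Theorems \ref{thm:main} and \ref{thm:higher}.

\section{Young functions associated with the constitutive law}\label{S:young}

We write $a\lesssim b$ if $a\le cb$, and $a\eqsim b$ if $a\lesssim b\lesssim a$. Up to the end of Section \ref{S:layer}, constants depend only on $n$, $p$, $L$, $\cP$ and $\cQ$. Any further dependence is shown by a subscript. In particular, no constant depends on $\nu$. The mean value of a function $w$ over a set $A$ is denoted by $w_A$.

For $\xi\in\HH$, the shifted Young function $\varphi_\xi$ is defined by
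\[
\varphi_\xi(t)=\int_0^t(\nu+|\xi|+s)^{p-2}s\,ds\qquad\text{for $t\ge0$,}
\]
and $\varphi_\xi^*$ is its Young conjugate. We use the following standard properties, all uniform in $\xi$; see \cite{DE,DKr}. First,
\begin{equation}\label{explicit}
\varphi_\xi(t)\eqsim(\nu+|\xi|+t)^{p-2}t^2,\qquad
\varphi^*_\xi(t)\eqsim\big((\nu+|\xi|)^{p-1}+t\big)^{p'-2}t^2.
\end{equation}
Hence, for $\lambda,t\ge0$,
\begin{equation}\label{scaling}
\varphi_\xi(\lambda t)\lesssim\max\{\lambda^2,\lambda^p\}\,\varphi_\xi(t),\qquad
\varphi^*_\xi(\lambda t)\lesssim\max\{\lambda^2,\lambda^{p'}\}\,\varphi^*_\xi(t).
\end{equation}
Thus both functions are subadditive up to a constant factor, and Young's inequality takes the forms
\begin{equation}\label{young}
st\le\varepsilon\varphi_\xi(s)+c_\varepsilon\varphi^*_\xi(t),\qquad
st\le c_\varepsilon\varphi_\xi(s)+\varepsilon\varphi^*_\xi(t)\qquad\text{for $\varepsilon>0$.}
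\end{equation}
Next, \eqref{structure} implies that
\begin{equation}\label{equiv}
(\cA(\xi)-\cA(\eta))\cdot(\xi-\eta)\eqsim|\cV(\xi)-\cV(\eta)|^2\eqsim\varphi_\xi(|\xi-\eta|)\eqsim\varphi_\xi^*(|\cA(\xi)-\cA(\eta)|).
\end{equation}
Finally, the shift can be changed according to the inequalities
\begin{equation}\label{shift}
\varphi_\xi(t)\le c_\varepsilon\varphi_\eta(t)+\varepsilon|\cV(\xi)-\cV(\eta)|^2,\qquad
\varphi^*_\xi(t)\le c_\varepsilon\varphi^*_\eta(t)+\varepsilon|\cV(\xi)-\cV(\eta)|^2,
\end{equation}
valid for $\xi,\eta\in\HH$, $t\ge0$ and $\varepsilon>0$. Note also that $\cV$ is a homeomorphism of $\HH$.

Two integral inequalities will be needed. Let $\Psi$ be one of the functions $\varphi_\xi$ and $\varphi^*_\xi$. If a linear operator $K$ is bounded on $L^2(\R^n)$, $L^p(\R^n)$ and $L^{p'}(\R^n)$, then
\begin{equation}\label{modular}
\int_{\R^n}\Psi(|Kw|)\,dx\le c_K\int_{\R^n}\Psi(|w|)\,dx.
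\end{equation}
Indeed, by \eqref{explicit}, $\Psi(t)\eqsim(b+t)^{s-2}t^2$ for some $b\ge0$ and $s\in\{p,p'\}$. The case $b=0$ is clear, so let $b>0$. If $s\ge2$, then $\Psi(t)\eqsim b^{s-2}t^2+t^s$, and \eqref{modular} is immediate. If $s<2$, then $\Psi(t)\eqsim\min\{b^{s-2}t^2,t^s\}$, and it suffices to apply the $L^2$ bound to $w\chi_{\{|w|\le b\}}$ and the $L^s$ bound to $w\chi_{\{|w|>b\}}$.

Moreover, if $A$ is a convex open set whose diameter and measure are comparable to $1$, then
\begin{equation}\label{poincare}
\int_A\Psi(|w-w_A|)\,dx\lesssim\int_A\Psi(|\nabla w|)\,dx.
\end{equation}
This follows from the bound $|w(x)-w_A|\lesssim\int_A|x-y|^{1-n}|\nabla w(y)|\,dy$, Jensen's inequality and \eqref{scaling}.

\section{Inequalities for complementary operators}\label{S:constraints}

Let $\cP$ and $\cQ$ be complementary, of orders $m_1$ and $m_2$, and put $m_0=\max\{m_1,m_2\}$. The ranks of $\cP(\zeta)$ and $\cQ(\zeta)$ are lower semicontinuous in $\zeta$ and, by \eqref{compl}, their sum equals $\dim\HH$. Both are therefore constant on $\R^n\setminus\{0\}$. It follows that the Moore--Penrose inverses $\cP(\zeta)^\dagger$ and $\cQ(\zeta)^\dagger$ are smooth there, and homogeneous of degrees $-m_1$ and $-m_2$. If $\Pi(\zeta)$ is the orthogonal projection onto $\ker\cP(\zeta)$, then
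\begin{equation}\label{proj}
\Pi(\zeta)=\cQ(\zeta)^\dagger\cQ(\zeta),\qquad \mathrm I-\Pi(\zeta)=\cP(\zeta)^\dagger\cP(\zeta).
\end{equation}

The first lemma says that a part of the strain and the complementary part of the stress control $\cV$.

\begin{lemma}[Pointwise inequality]\label{lem:pointwise}
For every unit vector $e\in\R^n$ and all $\xi,\eta\in\HH$,
\[
|\cV(\xi)-\cV(\eta)|^2\lesssim\varphi_\xi\big(|\cP(e)(\xi-\eta)|\big)+\varphi^*_\xi\big(|\cQ(e)(\cA(\xi)-\cA(\eta))|\big).
\]
\end{lemma}

\begin{proof}
Let $a=\xi-\eta$ and $b=\cA(\xi)-\cA(\eta)$. By \eqref{equiv} and \eqref{proj},
\[
|\cV(\xi)-\cV(\eta)|^2\lesssim a\cdot b=a\cdot\Pi(e)b+(\mathrm I-\Pi(e))a\cdot b\lesssim|a|\,|\cQ(e)b|+|\cP(e)a|\,|b|.
\]
By \eqref{young}, the last expression does not exceed
\[
\varepsilon\big(\varphi_\xi(|a|)+\varphi^*_\xi(|b|)\big)+c_\varepsilon\big(\varphi_\xi(|\cP(e)a|)+\varphi_\xi^*(|\cQ(e)b|)\big).
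\]
For small $\varepsilon$, the first term can be absorbed, owing to \eqref{equiv}.
\end{proof}

The second lemma is an estimate of div--curl type, in which one derivative is gained. Its proof uses the decomposition by Fourier multipliers from the theory of compensated compactness \cite{Mu,FM}.

\begin{lemma}[Integral inequality]\label{lem:divcurl}
Let $B$ be a ball, $\psi\in C_c^\infty(B)$, $\xi\in\HH$, and let $e\in\R^n$ be a unit vector. Assume that $W\in L^p(B;\HH)$ and $U\in L^{p'}(B;\HH)$ satisfy $\cP W=0$ and $\cQ U=0$ in $B$. If $\partial_eU\in L^{p'}(B)$, then
\begin{equation}\label{divcurl}
\bigg|\int_B\psi^2\,\partial_eU\cdot W\,dx\bigg|\lesssim\|\psi\|_{C^{m_0}}^2\int_B\big(\varphi_\xi(|W|)+\varphi_\xi^*(|U|)\big)\,dx.
\end{equation}
If $\partial_eW\in L^p(B)$, the same bound holds for $\int_B\psi^2\,U\cdot\partial_eW\,dx$.
\end{lemma}

\begin{proof}
We may assume that $\|\psi\|_{C^{m_0}}=1$. Fix a smooth radial function $\chi$ that vanishes near the origin and equals $1$ outside the unit ball. Let $K_1$ and $K_2$ be the Fourier multipliers with symbols
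\[
(1-\chi)\mathrm I+\chi(\mathrm I-\Pi)\qquad\text{and}\qquad\chi\Pi.
\]
They are self-adjoint, their sum is the identity, and by Mikhlin's theorem they are bounded on $L^s(\R^n)$ for $1<s<\infty$.

Since $\cP W=0$, the Leibniz rule gives
\[
\cP(\psi W)=\sum_{|\gamma|<m_1}\partial^\gamma(c_\gamma W),
\]
where the entries of the matrices $c_\gamma$ are linear combinations of derivatives of $\psi$ of order at most $m_1$. By \eqref{proj}, $\partial_eK_1(\psi W)$ is thus a sum of multipliers applied to $\psi W$ and to $c_\gamma W$. Up to constant factors, their symbols are
\[
(e\cdot\zeta)(1-\chi(\zeta))\qquad\text{and}\qquad(e\cdot\zeta)\,\zeta^\gamma\chi(\zeta)\cP(\zeta)^\dagger,\quad|\gamma|<m_1.
\]
All of them satisfy Mikhlin's condition. The same reasoning applies to $\partial_eK_2(\psi U)$, with $\cQ$ in place of $\cP$. From \eqref{modular} we infer that
\begin{equation}\label{gain}
\int_{\R^n}\big(\varphi_\xi(|\partial_eK_1(\psi W)|)+\varphi_\xi^*(|\partial_eK_2(\psi U)|)\big)\,dx\lesssim\int_B\big(\varphi_\xi(|W|)+\varphi_\xi^*(|U|)\big)\,dx.
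\end{equation}
On the other hand,
\begin{align*}
\int\psi^2\partial_eU\cdot W\,dx
&=\int\partial_e(\psi U)\cdot(K_1+K_2)(\psi W)\,dx-\int\psi\,\partial_e\psi\,U\cdot W\,dx\\
&=\int\big(\partial_eK_2(\psi U)\cdot\psi W-\psi U\cdot\partial_eK_1(\psi W)-\psi\,\partial_e\psi\,U\cdot W\big)\,dx.
\end{align*}
Young's inequality and \eqref{gain} yield \eqref{divcurl}. The second assertion follows by exchanging the roles of $U$ and $W$.
\end{proof}

\section{The interior estimate}\label{S:interior}

Given a solution $E$ of \eqref{system}, we write
\[
S=\cA(E),\qquad V=\cV(E).
\]
The size of the load at scale $r>0$ is measured by the function
\begin{equation}\label{Gr}
G_r(x)=
\begin{cases}
\varphi^*_{E(x)}\big(r|\nabla F(x)|\big)&\text{if $p\le2$,}\\[2pt]
\varphi^*_{E(x)}\big(r|\nabla F(x)|+r^2|\nabla^2F(x)|\big)&\text{if $p>2$.}
\end{cases}
\end{equation}
The system \eqref{system} is invariant under translations and dilations of the variable $x$, and the dilation by $r$ turns $G_r$ into $G_1$.

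The next lemma is a Caccioppoli inequality. For the system \eqref{fluid} with $f=0$, an estimate of this kind is proved in \cite{DKa}.

\begin{lemma}\label{lem:interior}
Assume that $E\in L^p(B_{2r};\HH)$ and $F\in W^{k(p)+1,p'}(B_{2r};\HH)$ satisfy \eqref{system} in a ball $B_{2r}$. Then $V\in W^{1,2}(B_r)$ and, for every $V_0\in\HH$,
\[
\int_{B_r}|\nabla V|^2dx\lesssim r^{-2}\int_{B_{2r}}\big(|V-V_0|^2+G_r\big)\,dx.
\]
\end{lemma}

\begin{proof}
Let $r=1$, and denote the integral on the right-hand side by $X$. Put $E_0=\cV^{-1}(V_0)$ and $\varphi=\varphi_{E_0}$, and define
\[
W=E-E_0,\qquad U=S-\cA(E_0)-(F-F_{B_2}).
\]
Then $\cP W=0$ and $\cQ U=0$. By \eqref{equiv}, \eqref{shift} and \eqref{poincare},
\begin{equation}\label{int1}
\int_{B_2}\big(\varphi(|W|)+\varphi^*(|U|)+\varphi^*(|\nabla F|)\big)\,dx\lesssim X.
\end{equation}
If $p>2$, then also $\int_{B_2}\varphi^*(|\nabla^2F|)\,dx\lesssim X$.

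Fix a unit vector $e$ and $h\in(0,\frac12)$. For a function $w$ on $B_2$, define on $B_{3/2}$
\[
\delta w=\frac{w(\cdot+he)-w}{h},\qquad w^h=\int_0^1w(\cdot+the)\,dt,
\]
so that $\delta w=\partial_ew^h$. Both operations commute with $\cP$ and $\cQ$. By Jensen's inequality and \eqref{int1},
\begin{equation}\label{int2}
\int_{B_{3/2}}\big(\varphi(|W^h|)+\varphi^*(|U^h|)+\varphi^*(|\delta F|)\big)\,dx\lesssim X,
\end{equation}
and, if $p>2$, the same bound holds for $\varphi^*(|\nabla\delta F|)$.

Set $I(\sigma)=\int_{B_\sigma}|\delta V|^2dx$. Given $1\le\sigma<\tau\le\frac32$, choose $\psi\in C_c^\infty(B_\tau)$ with $\psi=1$ on $B_\sigma$ and $\Lambda:=\|\psi\|_{C^{m_0}}\lesssim(\tau-\sigma)^{-m_0}$. By \eqref{equiv},
\begin{equation}\label{int3}
I(\sigma)\lesssim\int\psi^2\,\delta S\cdot\delta E\,dx=\int\psi^2\,\delta U\cdot\delta W\,dx+\int\psi^2\,\delta F\cdot\delta W\,dx.
\end{equation}
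We claim that, for every $\lambda\in(0,1)$,
\begin{equation}\label{int4}
I(\sigma)\lesssim\Lambda^2\big(\lambda I(\tau)+\lambda^{-\max\{p,p'\}}X\big).
\end{equation}

Assume first that $p\le2$. By \eqref{shift}, \eqref{scaling} and \eqref{equiv},
\[
\varphi(|\delta W|)\lesssim h^{-2}\varphi_E(|E(\cdot+he)-E|)+|V-V_0|^2\lesssim|\delta V|^2+|V-V_0|^2.
\]
Hence $\int_{B_\tau}\varphi(|\delta W|)\,dx\lesssim I(\tau)+X$. In the first integral on the right-hand side of \eqref{int3}, we write $\delta U=\partial_eU^h$ and apply Lemma \ref{lem:divcurl} in $B_\tau$ to the fields $\lambda\,\delta W$ and $\lambda^{-1}U^h$. In the second one, we use
\[
|\delta F|\,|\delta W|\le\varphi(\lambda|\delta W|)+\varphi^*(\lambda^{-1}|\delta F|).
\]
In view of \eqref{scaling} and \eqref{int2}, this gives \eqref{int4}.

Assume next that $p>2$. Now $p'<2$, and the same three properties give
\[
\varphi^*(|\delta S|)\lesssim h^{-2}\varphi^*_E(|S(\cdot+he)-S|)+|V-V_0|^2\lesssim|\delta V|^2+|V-V_0|^2.
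\]
Hence $\int_{B_\tau}\varphi^*(|\delta U|)\,dx\lesssim I(\tau)+X$. We write $\delta W=\partial_eW^h$, and estimate the first integral in \eqref{int3} by the second part of Lemma \ref{lem:divcurl}, applied to $\lambda^{-1}W^h$ and $\lambda\,\delta U$. The second integral equals
\[
-\int\partial_e(\psi^2\delta F)\cdot W^h\,dx,
\]
which is at most $c\Lambda^2X$ by Young's inequality and \eqref{int2}. Thus \eqref{int4} holds in this case too.

Choosing $\lambda$ to be a small multiple of $\Lambda^{-2}$, we obtain
\[
I(\sigma)\le\tfrac12I(\tau)+c(\tau-\sigma)^{-\gamma}X
\]
for some $\gamma=\gamma(p,m_0)$. The iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} gives $I(1)\lesssim X$. Since this bound is uniform in $h$ and $e$, the conclusion follows.
\end{proof}

\section{Decay in a thin layer}\label{S:layer}

In this section $x=(x',x_n)$ are arbitrary orthonormal coordinates. A rotation $R$ replaces the symbols by $\cP(R\zeta)$ and $\cQ(R\zeta)$, and the constants below can be chosen independently of $R$. We denote by $\nabla'$ the gradient in $x'$, and by $B'_r$ the ball of radius $r$ centred at the origin of $\R^{n-1}$. For $r>0$ and $0<\vartheta\le\frac1{16}$, consider the cylinders
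\[
C=B_r'\times(\vartheta r,r),\qquad C_1=B'_r\times(\vartheta r,6\vartheta r),\qquad C_2=B'_{r/2}\times(2\vartheta r,5\vartheta r).
\]
They stay at a positive distance from the hyperplane $\{x_n=0\}$. For this reason they will fit inside a curved domain, and the boundary will not have to be flattened.

Throughout the section, $E\in L^p$ and $F\in W^{k(p)+1,p'}$ satisfy \eqref{system} in a neighbourhood of $\overline C$. By Lemma \ref{lem:interior}, $V\in W^{1,2}(C)$. Recall that $\kappa=\min\{p,p'\}\in(1,2]$.

\begin{lemma}\label{lem:layer}
One has
\begin{equation}\label{layer}
\int_{C_1}|V-V_{C_1}|^2dx\le c\,\vartheta^{1+\kappa}\int_Cx_n^2|\partial_nV|^2dx+c_\vartheta\int_C\big(r^2|\nabla'V|^2+G_r\big)\,dx,
\end{equation}
where $c$ does not depend on $\vartheta$.
\end{lemma}

\begin{proof}
Let $r=1$, $I=(\vartheta,1)$ and $J=(\vartheta,6\vartheta)$. Put
\[
X=\int_C|V-V_C|^2dx,\qquad T=\int_C\big(|\nabla'V|^2+G_1\big)\,dx,
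\]
and set $E_0=\cV^{-1}(V_C)$, $S_0=\cA(E_0)$ and $\varphi=\varphi_{E_0}$.

\smallskip\noindent
\textbf{Step 1:} \emph{horizontal averages.}
For $t\in I$, let $\bar V(t)$ be the mean value of $V(\cdot,t)$ over $B_1'$, and define
\[
\bar E(t)=\cV^{-1}(\bar V(t)),\qquad\bar S(t)=\cA(\bar E(t)).
\]
These functions are continuous on $\overline I$, and we regard them as functions of $x_n$ on $C$. The Poincar\'e inequality in $B_1'$ gives
\begin{equation}\label{lay0}
\int_C|V-\bar V|^2dx\lesssim T.
\end{equation}
Consider the remainders
\[
W=E-\bar E,\qquad U=S-\bar S-(F-F_C).
\]
By \eqref{equiv}, both $\varphi_E(|E-\bar E|)$ and $\varphi_E^*(|S-\bar S|)$ are comparable to $|V-\bar V|^2$. We change the shift from $E$ to $E_0$ by means of \eqref{shift}, and use \eqref{poincare} for $F$. For every $\varepsilon\in(0,1)$, this yields
\begin{equation}\label{lay1}
Y:=\int_C\big(\varphi(|W|)+\varphi^*(|U|)\big)\,dx\le\varepsilon X+c_\varepsilon T.
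\end{equation}

\smallskip\noindent
\textbf{Step 2:} \emph{approximation by polynomials.}
Since $\bar E$ depends on $x_n$ only and $\cP E=0$, we have
\[
\partial_n^{m_1}\big(\cP(e_n)\bar E\big)=-\cP W\qquad\text{in $C$.}
\]
Test this identity in the variable $x'$ with a fixed function in $C_c^\infty(B_1')$ of integral $1$. All derivatives in $x'$ fall on this function, and we obtain
\[
\big(\cP(e_n)\bar E\big)^{(m_1)}=\sum_{k=0}^{m_1}a_k^{(k)}\quad\text{in $\mathcal D'(I)$},\qquad\text{where}\quad|a_k(t)|\lesssim\int_{B_1'}|W(x',t)|\,dx'.
\]
The identity $\partial_n^{m_2}(\cQ(e_n)\bar S)=-\cQ U$ is treated in the same way. Integrating $m_1$ and $m_2$ times, respectively, we find polynomials $\ell_1$ and $\ell_2$ of degree less than $m_0$ such that
\begin{equation}\label{lay2}
\cP(e_n)(\bar E-E_0)=\ell_1+a,\qquad\cQ(e_n)(\bar S-S_0)=\ell_2+b\qquad\text{a.e.\ in $I$,}
\end{equation}
where
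\[
|a(t)|\lesssim\int_{B_1'}|W(x',t)|\,dx'+\int_C|W|\,dx,\qquad
|b(t)|\lesssim\int_{B_1'}|U(x',t)|\,dx'+\int_C|U|\,dx.
\]
By Jensen's inequality, the function $\omega=\varphi(|a|)+\varphi^*(|b|)$ satisfies
\begin{equation}\label{lay3}
\int_I\omega\,dt\lesssim Y.
\end{equation}
Let $A_i=\int_I|\ell_i|\,dt$. Since $|I|\ge\frac12$ and the degrees are bounded,
\begin{equation}\label{lay4}
\sup_I\big(|\ell_i|+|\ell_i'|\big)\lesssim A_i\qquad\text{for $i=1,2$.}
\end{equation}
Moreover, by \eqref{equiv},
\[
\int_I\big(\varphi(|\bar E-E_0|)+\varphi^*(|\bar S-S_0|)\big)\,dt\lesssim\int_I|\bar V-V_C|^2dt\lesssim X.
\]
Together with \eqref{lay2}, \eqref{lay3} and Jensen's inequality, this gives
\begin{equation}\label{lay5}
\varphi(A_1)+\varphi^*(A_2)\lesssim X+Y.
\end{equation}

\smallskip\noindent
\textbf{Step 3:} \emph{oscillation of $\bar V$.}
Apply Lemma \ref{lem:pointwise} with $e=e_n$, $\xi=E_0$ and $\eta=\bar E(t)$. By \eqref{lay2}, \eqref{lay4} and \eqref{lay5},
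\begin{equation}\label{lay6}
|\bar V(t)-V_C|^2\lesssim X+Y+\omega(t)\qquad\text{for a.e.\ $t\in I$.}
\end{equation}
Apply the same lemma with $\xi=\bar E(t)$ and $\eta=\bar E(s)$, where $s,t\in J$. By \eqref{lay4}, $|\ell_i(t)-\ell_i(s)|\lesssim\vartheta A_i$. Hence, for a.e.\ $s$ and $t$,
\begin{align*}
|\bar V(t)-\bar V(s)|^2\lesssim{}&\varphi_{\bar E(t)}(\vartheta A_1)+\varphi^*_{\bar E(t)}(\vartheta A_2)\\
&+\varphi_{\bar E(t)}\big(|a(t)|+|a(s)|\big)+\varphi^*_{\bar E(t)}\big(|b(t)|+|b(s)|\big).
\end{align*}
By \eqref{scaling}, \eqref{shift} and \eqref{lay5}, the sum of the first two terms is at most
\[
c\,\vartheta^\kappa\big(\varphi_{\bar E(t)}(A_1)+\varphi^*_{\bar E(t)}(A_2)\big)\lesssim\vartheta^\kappa\big(X+Y+|\bar V(t)-V_C|^2\big).
\]
By \eqref{shift}, used with the parameter $\vartheta^\kappa$, the sum of the last two terms is at most
\[
c_\vartheta\big(\omega(t)+\omega(s)\big)+2\vartheta^\kappa|\bar V(t)-V_C|^2.
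\]
Inserting \eqref{lay6}, we arrive at
\[
|\bar V(t)-\bar V(s)|^2\le c\,\vartheta^\kappa X+c_\vartheta\big(Y+\omega(t)+\omega(s)\big).
\]

\smallskip\noindent
\textbf{Step 4:} \emph{conclusion.}
Average the last inequality over $s\in J$ and integrate it over $t\in J$. The mean value of $\bar V$ over $J$ is $V_{C_1}$, and $|J|=5\vartheta$. In view of \eqref{lay0} and \eqref{lay3}, it follows that
\[
\int_{C_1}|V-V_{C_1}|^2dx\le c\,\vartheta^{1+\kappa}X+c_\vartheta Y+c\,T.
\]
Now use \eqref{lay1}, with $\varepsilon$ so small that $c_\vartheta\varepsilon\le\vartheta^{1+\kappa}$. We obtain
\begin{equation}\label{lay7}
\int_{C_1}|V-V_{C_1}|^2dx\le c\,\vartheta^{1+\kappa}X+c_\vartheta T.
\end{equation}
Finally, Hardy's inequality $\int_I|w|^2dt\le4\int_It^2|w'|^2dt$ holds for $w\in W^{1,2}(I)$ with $w(1)=0$. Therefore, by \eqref{lay0},
\[
X\le\int_C|V-\bar V(1)|^2dx\lesssim T+\int_It^2|\bar V'|^2dt\lesssim T+\int_Cx_n^2|\partial_nV|^2dx.
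\]
This estimate and \eqref{lay7} prove \eqref{layer}.
\end{proof}

The two solutions of Example \ref{ex} show that the exponent $1+\kappa$ in \eqref{layer} cannot be increased in general. All that we shall use is that it exceeds $2$.

\begin{proposition}\label{prop:layer}
One has
\[
\int_{C_2}|\nabla V|^2dx\le c\,\vartheta^{\kappa-1}\int_C\frac{x_n^2}{r^2}\,|\nabla V|^2dx+c_\vartheta\int_C\big(|\nabla'V|^2+r^{-2}G_r\big)\,dx,
\]
where $c$ does not depend on $\vartheta$.
\end{proposition}

\begin{proof}
Cover $C_2$ by balls of radius $\vartheta r/2$, centred in $C_2$, whose doubles have overlap bounded in terms of $n$. These doubles are contained in $C_1$. Apply Lemma \ref{lem:interior} in each of them, with $V_0=V_{C_1}$, and add the results. Since $G_{\vartheta r/2}\le G_r$,
\[
\int_{C_2}|\nabla V|^2dx\lesssim(\vartheta r)^{-2}\int_{C_1}\big(|V-V_{C_1}|^2+G_r\big)\,dx.
\]
The conclusion follows from Lemma \ref{lem:layer}.
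\end{proof}

\section{Proof of Theorem \ref{thm:principle}}\label{S:principle}

\begin{proof}[Proof of Theorem \ref{thm:principle}]
Constants may now depend also on $\Omega$ and $\nn$. Let $d$ be the signed distance from $\partial\Omega$, positive in $\Omega$. By Lemma \ref{lem:interior}, $V\in W^{1,2}_{\rm loc}(\Omega)$. Set
\[
\cM_0=\int_\Omega(\nu+|E|)^p\,dx+\|F\|^{p'}_{W^{k(p)+1,p'}(\Omega)},\qquad
\cM=\cM_0+\int_\Omega|\nabla_\tau V|^2dx,
\]
and assume that $\cM<\infty$. We have to bound
\[
D(s)=\int_{\{d>s\}}|\nabla V|^2dx
\]
by $c\cM$, uniformly for $s>0$.

\smallskip\noindent
\textbf{Step 1:} \emph{the load and a preliminary bound.}
Write $G(x)=G_{d(x)}(x)$. We claim that
\begin{equation}\label{load}
\int_\Omega d^{-2}G\,dx\lesssim\cM_0.
\end{equation}
If $p\le2$, then \eqref{explicit} gives
\[
d^{-2}G\lesssim\big((\nu+|E|)^{p-1}+|\nabla F|\big)^{p'-2}|\nabla F|^2\lesssim(\nu+|E|)^p+|\nabla F|^{p'},
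\]
and \eqref{load} follows. If $p>2$, then $\varphi_\xi^*(t)\lesssim t^{p'}$, and hence
\[
d^{-2}G\lesssim d^{p'-2}|\nabla F|^{p'}+|\nabla^2F|^{p'}.
\]
By the trace inequality, $\int_{\{0<d<s\}}|\nabla F|^{p'}dx\lesssim s\|F\|^{p'}_{W^{2,p'}(\Omega)}$ for $s>0$. Since $p'-2>-1$, summation over dyadic values of $s$ yields \eqref{load}.

Next, cover $\{d>s\}$ by balls of radius $s/4$, centred in this set, whose doubles have bounded overlap. Lemma \ref{lem:interior} with $V_0=0$, and \eqref{load}, give
\begin{equation}\label{rough}
D(s)\lesssim s^{-2}\int_\Omega\big(|V|^2+G\big)\,dx\lesssim s^{-2}\cM_0\qquad\text{for $s>0$.}
\end{equation}

\smallskip\noindent
\textbf{Step 2:} \emph{cylinders along the boundary.}
Fix $\vartheta\in(0,\frac1{16}]$ and $\varepsilon\in(0,1)$. For $z\in\partial\Omega$, take orthonormal coordinates with origin at $z$ and with $e_n$ equal to the inner normal. Since $\Omega$ is a bounded $C^1$ domain and $\nn$ is uniformly continuous, there is $r_0=r_0(\vartheta,\varepsilon)\in(0,1)$, independent of $z$, such that, for $0<r\le r_0$,
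\[
|d(x)-x_n|\le\tfrac12\vartheta r\quad\text{in $B_{2r}(z)$},\qquad
|\nn\otimes\nn-e_n\otimes e_n|\le\varepsilon\quad\text{in $\Omega\cap B_{2r}(z)$.}
\]
Consider the sets
\begin{align*}
A(z,r)&=\{x\in B_{r/2}(z):\ 3\vartheta r<d(x)<4\vartheta r\},\\
A^*(z,r)&=\{x\in B_{2r}(z):\ \tfrac12\vartheta r<d(x)<2r\}.
\end{align*}
The cylinders of Section \ref{S:layer} satisfy
\[
A(z,r)\subset C_2,\qquad C\subset A^*(z,r),\qquad\overline C\subset\Omega.
\]
On $C$ we have $x_n\le2d$ and $|\nabla'V|\le|\nabla_\tau V|+\varepsilon|\nabla V|$. By \eqref{scaling}, we also have $r^{-2}G_r\le c_\vartheta d^{-2}G$ there. Proposition \ref{prop:layer} therefore gives
\begin{equation}\label{local}
\int_{A(z,r)}|\nabla V|^2dx\le\int_{A^*(z,r)}\Big(c\,\vartheta^{\kappa-1}\frac{d^2}{r^2}|\nabla V|^2+c_\vartheta\big(\varepsilon^2|\nabla V|^2+|\nabla_\tau V|^2+d^{-2}G\big)\Big)\,dx.
\end{equation}

\smallskip\noindent
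\textbf{Step 3:} \emph{integration over all cylinders.}
Let $0<s<\vartheta r_0/2$. We integrate \eqref{local} over $z\in\partial\Omega$ and $r\in(2s/\vartheta,r_0)$ with respect to the measure $r^{-n}\,dr\,d\cH^{n-1}(z)$, and use Fubini's theorem. Recall that $\cH^{n-1}(\partial\Omega\cap B_\rho(z))\eqsim\rho^{n-1}$ for $z\in\partial\Omega$ and $0<\rho\le4$.

Suppose that $8s<d(x)<3\vartheta r_0$. Every $r$ between $d(x)/(4\vartheta)$ and $d(x)/(3\vartheta)$ lies in the range of integration and satisfies $d(x)<r/4$. For such $r$, we have $x\in A(z,r)$ whenever $z$ is within distance $r/4$ of a boundary point nearest to $x$. The set of pairs $(z,r)$ with $x\in A(z,r)$ has thus measure at least $c\log\frac43$, with $c>0$ independent of $\vartheta$.

In the opposite direction, if $x\in A^*(z,r)$ and $r$ lies in the range of integration, then
\[
d(x)>s,\qquad\frac{d(x)}2<r<\frac{2d(x)}\vartheta,\qquad z\in B_{2r}(x).
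\]
Moreover,
\[
\int_{d/2}^{\infty}\frac{d^2}{r^2}\,\frac{dr}r=2,\qquad\int_{d/2}^{2d/\vartheta}\frac{dr}r=\log\frac4\vartheta.
\]
Taking \eqref{load} into account, we conclude that
\begin{equation}\label{global}
D(8s)\le D(2\vartheta r_0)+\big(c\,\vartheta^{\kappa-1}+c_\vartheta\varepsilon^2\big)D(s)+c_\vartheta\cM,
\end{equation}
where $c$ is independent of $\vartheta$ and $\varepsilon$, and $c_\vartheta$ is independent of $\varepsilon$.

\smallskip\noindent
\textbf{Step 4:} \emph{conclusion.}
Since $\kappa>1$, we can fix first $\vartheta$ and then $\varepsilon$ so that the coefficient of $D(s)$ in \eqref{global} is at most $\frac1{128}$. This also fixes $r_0$, and $D(2\vartheta r_0)\lesssim\cM$ by \eqref{rough}. Thus
\[
D(8s)\le\tfrac1{128}D(s)+c\cM\qquad\text{for $0<s<\vartheta r_0/2$.}
\]
Iterating this inequality and using \eqref{rough} once more, we obtain, for such $s$ and every $k\in\mathbb N$,
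\[
D(s)\le128^{-k}D(8^{-k}s)+2c\cM\le c'\,2^{-k}s^{-2}\cM+2c\cM.
\]
Letting $k\to\infty$ and then $s\to0$ proves \eqref{principle}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:higher}}\label{S:main}

It remains to estimate the tangential derivatives. We use Nirenberg's method of differences \cite{Ni}, along volume-preserving flows tangent to the boundary. Related arguments for nonlinear problems can be found in \cite{Sa,Kn06,BR20,BD}.

We begin with two facts about a coercive operator $\DD$ of order $m$ and a bounded smooth domain $O$. The first is the inequality
\begin{equation}\label{korn}
\|v\|_{W^{m,p}(O)}\lesssim\|\DD v\|_{L^p(O)}+\|v\|_{L^p(O)}\qquad\text{for $v\in W^{m,p}(O;\R^N)$,}
\end{equation}
proved in \cite{Sm}. For $\DD=\cE$ it is Korn's inequality.

The second concerns the formal adjoint $\DD^*$. As in \cite{VS}, put $\Delta(\zeta)=\DD(\zeta)^T\DD(\zeta)$ and define a homogeneous operator $\cP_\DD$ by
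\[
\cP_\DD(\zeta)=\det\Delta(\zeta)\,\mathrm I-\DD(\zeta)\operatorname{adj}\Delta(\zeta)\,\DD(\zeta)^T.
\]
Then $\cP_\DD\DD=0$, and $\ker\cP_\DD(\zeta)$ is the range of $\DD(\zeta)$ for $\zeta\ne0$. Hence $\cP_\DD$ and $\DD^*$ are complementary. Furthermore, for every $f\in W^{k(p),p'}(O;\R^N)$ there is $F$ such that
\begin{equation}\label{potential}
\DD^*F=f\quad\text{in $O$},\qquad\|F\|_{W^{k(p)+1,p'}(O)}\lesssim\|f\|_{W^{k(p),p'}(O)}.
\end{equation}
To construct it, extend $f$ to a periodic function with mean zero on a large cube, and set $F=\DD(\DD^*\DD)^{-1}f$. The bound follows from the periodic version of Mikhlin's theorem.

Now let $Z\in C_c^\infty(\R^n;\R^n)$ be divergence-free and tangent to $\partial O$. Its flow $\Phi_h$ preserves $O$ and the Lebesgue measure. We write $w_h=w\circ\Phi_h$. Let $M_h(x)$ be an $N\times N$ matrix depending smoothly on $(h,x)$, with $M_0=\mathrm I$, and assume that the operators
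\[
T_hv=(M_hv)\circ\Phi_h
\]
satisfy $T_{-h}T_h=\mathrm{Id}$. In the next lemma, constants depend on $O$, $\DD$, $Z$, $M$, $p$ and $L$.

\begin{lemma}\label{lem:tangential}
Let $u\in W^{m,p}(O;\R^N)$ and $f\in W^{k(p),p'}(O;\R^N)$. Put $E=\DD u$, $S=\cA(E)$, $V=\cV(E)$, and
\[
R=\nu+\|u\|_{W^{m,p}(O)}+\|f\|_{W^{k(p),p'}(O)}^{1/(p-1)}.
\]
There are constants $c_1,c_2>0$ such that, for $0<h\le1$, the function $w=2u-T_hu-T_{-h}u$ satisfies
\[
\int_O\big(S\cdot\DD w-f\cdot w\big)\,dx\ge c_1\int_O|V_h-V|^2dx-c_2h^2R^p.
\]
\end{lemma}

\begin{proof}
All norms are taken over $O$. Put $y=\|V_h-V\|_{L^2}$. By the chain rule and Taylor's formula in $h$, for $|\alpha|\le m$ and $|h|\le1$,
\begin{equation}\label{expansion}
\partial^\alpha T_hv=\big(\partial^\alpha v+hL_\alpha v+h^2L_{\alpha,h}v\big)\circ\Phi_h.
\end{equation}
Here $L_\alpha$ and $L_{\alpha,h}$ are linear differential operators of order at most $m$. The coefficients of $L_\alpha$ are smooth and independent of $h$, and those of $L_{\alpha,h}$ are uniformly bounded on $O$. We also have
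\begin{equation}\label{translation}
\|T_hv-v\|_{L^p}\lesssim|h|\,\|v\|_{W^{1,p}}.
\end{equation}
Let $H=\sum_{|\alpha|=m}\DD_\alpha L_\alpha u$. Since $\|S\|_{L^{p'}}\lesssim R^{p-1}$, the expansion \eqref{expansion} gives
\[
\int_OS\cdot\DD w\,dx\ge\int_OS\cdot(2E-E_h-E_{-h})\,dx-h\int_OS\cdot(H_h-H_{-h})\,dx-ch^2R^p.
\]
As $\Phi_h$ preserves the measure, the first integral on the right-hand side equals $\int_O(S_h-S)\cdot(E_h-E)\,dx$. By \eqref{equiv}, it is comparable to $y^2$. In view of Young's inequality, it suffices to show that
\begin{equation}\label{errors}
h\bigg|\int_OS\cdot(H_h-H_{-h})\,dx\bigg|+\bigg|\int_Of\cdot w\,dx\bigg|\lesssim h\,y\,R^{p/2}+h^2R^p.
\end{equation}
We shall use the factorization $w=(T_{-h}-\mathrm{Id})(T_hu-u)$.

Assume that $p\le2$. Then $|E_h-E|\lesssim(\nu+|E|+|E_h|)^{\frac{2-p}2}|V_h-V|$, so that H\"older's inequality gives $\|E_h-E\|_{L^p}\lesssim yR^{1-p/2}$. By \eqref{korn}, \eqref{expansion} and \eqref{translation},
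\[
\|T_hu-u\|_{W^{m,p}}\lesssim\|E_h-E\|_{L^p}+hR\lesssim yR^{1-p/2}+hR.
\]
By \eqref{expansion} again, the same bound holds for $\|(\partial^\alpha u)_h-\partial^\alpha u\|_{L^p}$ whenever $|\alpha|\le m$. The coefficients of $L_\alpha$ are Lipschitz continuous, and hence
\[
\|H_h-H_{-h}\|_{L^p}\le2\|H_h-H\|_{L^p}\lesssim yR^{1-p/2}+hR.
\]
Moreover, by \eqref{translation},
\[
\|w\|_{L^p}\lesssim h\|T_hu-u\|_{W^{1,p}}\lesssim h\big(yR^{1-p/2}+hR\big).
\]
Since $\|S\|_{L^{p'}}+\|f\|_{L^{p'}}\lesssim R^{p-1}$, the inequality \eqref{errors} follows.

Assume that $p>2$. In this case we move the differences onto $S$ and $f$. Since $|S_h-S|\lesssim(\nu+|E|+|E_h|)^{\frac{p-2}2}|V_h-V|$, we have $\|S_h-S\|_{L^{p'}}\lesssim yR^{p/2-1}$. Therefore,
\[
\bigg|\int_OS\cdot(H_h-H_{-h})\,dx\bigg|=\bigg|\int_O(S_{-h}-S_h)\cdot H\,dx\bigg|\lesssim yR^{p/2}.
\]
The adjoint of $T_{-h}$ maps $f$ to $M_{-h}^Tf_h$, and $\|M_{-h}^Tf_h-f\|_{L^{p'}}\lesssim h\|f\|_{W^{1,p'}}$. Hence
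\[
\bigg|\int_Of\cdot w\,dx\bigg|=\bigg|\int_O(M_{-h}^Tf_h-f)\cdot(T_hu-u)\,dx\bigg|\lesssim h^2R^p.
\]
Thus \eqref{errors} holds in this case as well.
\end{proof}

The vector fields to be used are the following. Let $\rho\in C_c^\infty(\R^n)$ agree near $\Sigma$ with the signed distance from $\Sigma$, with $\nabla\rho=\nn$ on $\Sigma$, and extend $\nn$ to $\R^n$ as $\nabla\rho$. For $1\le a<b\le n$, set
\[
Z_{ab}=\partial_a\rho\,e_b-\partial_b\rho\,e_a.
\]
Then $\divergence Z_{ab}=0$ and $Z_{ab}\cdot\nabla\rho=0$. The flow of $Z_{ab}$ thus preserves $\rho$, the Lebesgue measure, each component of $\Sigma$, and each $\Omega_i$. Near $\Sigma$, where $|\nabla\rho|=1$, Lagrange's identity gives
\begin{equation}\label{lagrange}
\sum_{a<b}|\nabla w\,Z_{ab}|^2=|\nabla_\tau w|^2
\end{equation}
for every weakly differentiable function $w$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Denote by $\cM$ the right-hand side of \eqref{main-est} with $c=1$, and write $V=\cV_i(\cE u)$ and $S=\cA_i(\cE u)$ in $\Omega_i$.

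\smallskip\noindent
\textbf{Step 1:} \emph{the system in each phase.}
Let $\Omega_i$ be a solid phase. The choice $v=u\pm\phi$ in \eqref{VI}, with $\phi\in C_c^\infty(\Omega_i;\R^n)$, gives $-\divergence S=f$. With $F$ as in \eqref{potential} for $\DD=\cE$, the field $E=\cE u$ solves \eqref{system} for the complementary pair $\cP=\cP_\cE$ and $\cQ=\divergence$.

Let $\Omega_i$ be a fluid phase. Now $\HH$ is the space of trace-free symmetric matrices. Let $\cP$ be the restriction of $\cP_\cE$ to $\HH$-valued functions, and let $\cQ=\curl\divergence$, where $(\curl w)_{ab}=\partial_aw_b-\partial_bw_a$. For $\zeta\ne0$,
\[
\ker\cP(\zeta)=\{w\otimes\zeta+\zeta\otimes w:\ w\cdot\zeta=0\},\qquad
\ker\cQ(\zeta)=\{\sigma\in\HH:\ \sigma\zeta\in\R\zeta\}.
\]
Hence \eqref{compl} holds. Take $F$ as before and replace it by its trace-free part. This does not change $\curl\divergence F$. The choice $v=u\pm(\partial_a\psi\,e_b-\partial_b\psi\,e_a)$ in \eqref{VI}, with $\psi\in C_c^\infty(\Omega_i)$, shows that $\cQ(S-F)=0$.

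Theorem \ref{thm:principle} thus applies in every phase, and it is enough to prove that
\begin{equation}\label{goal}
\sum_i\int_{\Omega_i}|\nabla_\tau V|^2dx\lesssim\cM.
\end{equation}

\smallskip\noindent
\textbf{Step 2:} \emph{admissible variations.}
Let $\Phi_h$ be the flow of one of the fields $Z_{ab}$, and take $M_h=\nabla\Phi_{-h}$. Then
\[
T_hv=(\nabla\Phi_h)^{-1}\,v\circ\Phi_h
\]
is the Piola transform of $v$, and $T_{-h}T_h=\mathrm{Id}$. Since $\Phi_h$ preserves the Lebesgue measure and the function $\rho$,
\[
\divergence T_hv=(\divergence v)\circ\Phi_h,\qquad\nabla\rho\cdot T_hv=(\nabla\rho\cdot v)\circ\Phi_h.
\]
Furthermore, $[T_hv]=(M_h[v])\circ\Phi_h$ on $\Sigma$. Thus $T_h$ preserves incompressibility and each of the constraints \eqref{constraints}.

The tangential Jacobian of $\Phi_h$ on $\Sigma$ equals
\[
\det\nabla\Phi_h\;|(\nabla\Phi_h)^{-T}\nn|=|\nn\circ\Phi_h|=1.
\]
Consequently,
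\[
j(T_hu)=\int_\Sigma\beta\,|M_h[u]|^q\,d\cH^{n-1},\qquad
\int_{\partial\Omega_i}g_i\cdot T_hu_i\,d\cH^{n-1}=\int_{\partial\Omega_i}(g_i\circ\Phi_{-h})\cdot M_hu_i\,d\cH^{n-1}.
\]
In particular, $T_hu\in\cK$. For $|h|\le1$, the matrices $M_h$ and their inverses are uniformly bounded. Hence, for every $z\in\R^n$, the function $h\mapsto|M_hz|^q$ is smooth, and its second derivative is bounded by $c|z|^q$. Set $w=2u-T_hu-T_{-h}u$. Taylor's formula, the trace inequality and Young's inequality give
\begin{equation}\label{surface}
\big|j(T_hu)+j(T_{-h}u)-2j(u)\big|+\sum_i\bigg|\int_{\partial\Omega_i}g_i\cdot w_i\,d\cH^{n-1}\bigg|\lesssim h^2\cM.
\end{equation}

\smallskip\noindent
\textbf{Step 3:} \emph{conclusion.}
Let $0<h\le1$. Choose $v=T_hu$ and $v=T_{-h}u$ in \eqref{VI}, and add the two inequalities. By \eqref{surface},
\[
\sum_i\int_{\Omega_i}\big(S\cdot\cE w-f\cdot w\big)\,dx\lesssim h^2\cM.
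\]
Lemma \ref{lem:tangential}, applied in each $\Omega_i$, then yields
\[
\sum_i\int_{\Omega_i}|V\circ\Phi_h-V|^2dx\lesssim h^2\cM.
\]
In a fluid phase the lemma is used with $\DD=\cE$ as well. This is legitimate, since its proof evaluates $\cA_i$ only at values of $\cE u$, which are trace-free.

Since $V\in W^{1,2}_{\rm loc}(\Omega_i)$, the quotients $(V\circ\Phi_h-V)/h$ converge to $\nabla V\,Z_{ab}$ in $L^2_{\rm loc}(\Omega_i)$ as $h\to0$. Hence
\[
\sum_i\int_{\Omega_i}|\nabla V\,Z_{ab}|^2dx\lesssim\cM\qquad\text{for all $a<b$.}
\]
By \eqref{lagrange}, this bounds the integrals in \eqref{goal} over a fixed neighbourhood of $\Sigma$. Outside this neighbourhood they are bounded by \eqref{rough}. Thus \eqref{goal} holds, and \eqref{main-est} follows from \eqref{principle} and \eqref{potential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
By \eqref{higher} and \eqref{potential}, the field $E=\DD u$ solves \eqref{system} with $\cP=\cP_\DD$ and $\cQ=\DD^*$. Let $\Sigma=\partial\Omega$, let $\Phi_h$ be the flow of $Z_{ab}$, and take $M_h=\mathrm I$. The operators $T_hv=v\circ\Phi_h$ preserve $W^{m,p}_l(\Omega)$, so that $2u-T_hu-T_{-h}u$ is an admissible test function in \eqref{higher}. With the notation of Lemma \ref{lem:tangential}, it follows that
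\[
\int_\Omega|V\circ\Phi_h-V|^2dx\lesssim h^2R^p.
\]
As in Step 3 above, \eqref{lagrange} and \eqref{rough} give $\int_\Omega|\nabla_\tau V|^2dx\lesssim R^p$. Theorem \ref{thm:principle} completes the proof.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also gives information on the usual mechanical quantities. If $p_i\le2$, then $|\nabla\cE u|\lesssim(\nu_i+|\cE u|)^{(2-p_i)/2}|\nabla\cV_i(\cE u)|$. The second derivatives of $u$ are linear combinations of first derivatives of $\cE u$, so that $u\in W^{2,p_i}(\Omega_i)$ by H\"older's inequality. If $p_i\ge2$, then $|\nabla\cA_i(\cE u)|\lesssim(\nu_i+|\cE u|)^{(p_i-2)/2}|\nabla\cV_i(\cE u)|$, and the stress belongs to $W^{1,p_i'}(\Omega_i)$. In a fluid phase with $p_i\ge2$, the system \eqref{fluid} then shows that $\pi\in W^{1,p_i'}(\Omega_i)$.
\end{remark}

\begin{thebibliography}{BBDR12}

\bibitem[BCDP26]{BCDP}
L.~Behn, A.~Cianchi, L.~Diening and F.~Peng, \emph{Maximal Sobolev regularity of the stress tensor for the symmetric gradient $p$-Laplace system}, arXiv preprint, 2026.

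\bibitem[BD24]{BD}
L.~Behn and L.~Diening, \emph{Global regularity for nonlinear systems with symmetric gradients}, Calc. Var. Partial Differential Equations \textbf{63} (2024); arXiv:2310.17310.

\bibitem[Bei05]{BdV}
H.~Beir\~ao da Veiga, \emph{On the regularity of flows with Ladyzhenskaya shear-dependent viscosity and slip or nonslip boundary conditions}, Comm. Pure Appl. Math. \textbf{58} (2005).

\bibitem[BKR11]{BKR}
H.~Beir\~ao da Veiga, P.~Kaplick\'y and M.~R\r{u}\v{z}i\v{c}ka, \emph{Boundary regularity of shear thickening flows}, J. Math. Fluid Mech. \textbf{13} (2011).

\bibitem[BBDR12]{BBDR}
L.~Belenki, L.~C. Berselli, L.~Diening and M.~R\r{u}\v{z}i\v{c}ka, \emph{On the finite element approximation of $p$-Stokes systems}, SIAM J. Numer. Anal. \textbf{50} (2012).

\bibitem[BR17]{BR17}
L.~C. Berselli and M.~R\r{u}\v{z}i\v{c}ka, \emph{Global regularity properties of steady shear thinning flows}, J. Math. Anal. Appl. \textbf{450} (2017); arXiv:1607.06297.

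\bibitem[BR20]{BR20}
L.~C. Berselli and M.~R\r{u}\v{z}i\v{c}ka, \emph{Global regularity for systems with $p$-structure depending on the symmetric gradient}, Adv. Nonlinear Anal. \textbf{9} (2020); arXiv:1712.02649.

\bibitem[DE08]{DE}
L.~Diening and F.~Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. \textbf{20} (2008).

\bibitem[DK13]{DKa}
L.~Diening and P.~Kaplick\'y, \emph{$L^q$ theory for a generalized Stokes system}, Manuscripta Math. \textbf{141} (2013).

\bibitem[DK08]{DKr}
L.~Diening and C.~Kreuzer, \emph{Linear convergence of an adaptive finite element method for the $p$-Laplacian equation}, SIAM J. Numer. Anal. \textbf{46} (2008).

\bibitem[Ebm06]{Eb}
C.~Ebmeyer, \emph{Regularity in Sobolev spaces of steady flows of fluids with shear-dependent viscosity}, Math. Methods Appl. Sci. \textbf{29} (2006).

\bibitem[FM99]{FM}
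I.~Fonseca and S.~M\"uller, \emph{$\mathcal A$-quasiconvexity, lower semicontinuity, and Young measures}, SIAM J. Math. Anal. \textbf{30} (1999).

\bibitem[Gia83]{Gi}
M.~Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem[KMS99]{KMS}
P.~Kaplick\'y, J.~M\'alek and J.~Star\'a, \emph{$C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions -- stationary Dirichlet problem}, Zap. Nauchn. Sem. POMI \textbf{259} (1999).

\bibitem[KT13]{KT}
P.~Kaplick\'y and J.~Tich\'y, \emph{Boundary regularity of flows under perfect slip boundary conditions}, Cent. Eur. J. Math. \textbf{11} (2013).

\bibitem[Kne04]{Kn04}
D.~Knees, \emph{On the regularity of weak solutions of quasi-linear elliptic transmission problems on polyhedral domains}, Z. Anal. Anwendungen \textbf{23} (2004).

\bibitem[Kne06]{Kn06}
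D.~Knees, \emph{Global regularity of the elastic fields of a power-law model on Lipschitz domains}, Math. Methods Appl. Sci. \textbf{29} (2006).

\bibitem[KO88]{KO}
V.~A. Kondrat'ev and O.~A. Oleinik, \emph{Boundary-value problems for the system of elasticity theory in unbounded domains. Korn's inequalities}, Russian Math. Surveys \textbf{43} (1988).

\bibitem[Mur81]{Mu}
F.~Murat, \emph{Compacit\'e par compensation: condition n\'ecessaire et suffisante de continuit\'e faible sous une hypoth\`ese de rang constant}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981).

\bibitem[Nir55]{Ni}
L.~Nirenberg, \emph{Remarks on strongly elliptic partial differential equations}, Comm. Pure Appl. Math. \textbf{8} (1955).

\bibitem[Sav98]{Sa}
G.~Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. \textbf{152} (1998).

\bibitem[SS97]{SS}
G.~A. Seregin and T.~N. Shilkin, \emph{Regularity for minimizers of some variational problems in plasticity theory}, Zap. Nauchn. Sem. POMI \textbf{243} (1997).

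\bibitem[Smi70]{Sm}
K.~T. Smith, \emph{Formulas to represent functions by their derivatives}, Math. Ann. \textbf{188} (1970).

\bibitem[Sob26]{CZ}
\emph{Sobolev regularity and Calder\'on--Zygmund estimates for the symmetric $p$-Laplace system}, preprint, 2026, arXiv:2612.30326.

\bibitem[VS13]{VS}
J.~Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. \textbf{15} (2013).

\end{thebibliography}

\end{document}
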